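\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\nbhd}{\mathcal U}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\gr}{GR}
\DeclareMathOperator{\crec}{CR}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain} \newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary} \newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition} \newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark} \newtheorem{remark}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\begin{document}

\title{A Homoclinic Orbit That Cannot Be Closed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An orbit homoclinic to a fixed point lies in Auslander's generalized recurrent set. On every closed manifold of dimension at least six, we construct a smooth diffeomorphism with a homoclinic point that is wandering for every $C^3$-close diffeomorphism. Thus the $C^r$ closing lemmas for generalized recurrence and for chain recurrence are false for all $r\ge3$, for maps and for flows. The obstruction is an explicit cubic vector field on $\R^6$ at a nonhyperbolic fixed point. It has codimension five, and for this example the exponent three is sharp.
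\end{abstract}

\maketitle

\section{Introduction}

The generalized recurrent set $\gr(f)$ of Auslander (\cite{Aus}; see \cite{A,AA} for maps) is the part of the dynamics that no continuous Lyapunov function can rule out. It lies between the nonwandering set and the chain recurrent set $\crec(f)$. Fathi and Pageault (\cite{FP}) and Wiseman (\cite{W}) have described it by chains: a point is generalized recurrent exactly when it lies on closed chains whose jumps are smaller than any sequence of tolerances fixed in advance. For a smooth system, it is natural to ask whether the jumps can be removed altogether. Can a generalized recurrent point be made periodic by a $C^r$-small perturbation?

This is the closing lemma for generalized recurrence. Peixoto (\cite{Pe}) proved it for planar flows, for every $r$, and Peixoto and Pugh (\cite{PP}) extended it to chain recurrence; both results assume some hyperbolicity of the singularities. For $r=1$, Pugh's closing lemma (\cite{Pu67}) covers nonwandering points. Bonatti and Crovisier (\cite{BC}) cover all chain recurrent points when the periodic orbits are hyperbolic, and in \cite{ABC} hyperbolicity is relaxed to a nonresonance condition. For $r>1$, Shi and Wang (\cite{SW}) close chain recurrent points of certain partially hyperbolic diffeomorphisms. The closest negative results restrict the perturbations. Gutierrez's example (\cite{G}) is a flow on a punctured torus, perturbed in the Whitney topology, and Herman's (\cite{H}) allows only Hamiltonian perturbations. (See \cite{AZ} for a survey.)

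We show that the answer is no for every $r\ge3$, with no restriction on the perturbations, on every closed manifold of dimension at least six. The failure occurs for the simplest kind of generalized recurrence, a single orbit that tends to a fixed point in both time directions. In dimension six we determine what every nearby map does. Either its eigenvalues at the fixed point satisfy five real conditions, and the homoclinic orbit persists; or they do not, and the orbit is no longer even chain recurrent. In both cases it is wandering. The same example gives a negative answer, for $r\ge3$, to the connecting problem (\cite{Pu92}), which asks whether a perturbation can join two orbits when the $\omega$-limit set of one meets the $\alpha$-limit set of the other.

The orbit arrives at the fixed point along one narrow cone and leaves along another, at speeds given by cubic terms. A $C^3$-small perturbation can overpower these terms only by changing the eigenvalues. Part of such a change is a growth rate, which we arrange to be the same on both cones, so that it helps one passage only by hindering the other. The remaining part bends the incoming cone, and any bending pushes orbits outward. Hence either an attractor blocks the way in or a repeller blocks the way out. Attractors and repellers also intercept the orbits in Gutierrez's example, but there they are built in; here the perturbation creates them.

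Our fixed point is resonant, and our homoclinic point is wandering. So the result does not decide the classical closing lemma for nonwandering points, nor the $C^r$ form of the Bonatti--Crovisier theorem under their hyperbolicity hypothesis. It also leaves open the case $r=2$.

Section~\ref{sect:defns} contains definitions and examples. We introduce the cubic vector field in Section~\ref{sect:cubic} and construct the trapping regions in Section~\ref{sect:trap}. The main result, Theorem~\ref{thm:main}, is proved in Section~\ref{sect:closing}. Section~\ref{sect:other} treats flows, higher dimensions, analytic systems, and the sharpness of the exponent.

\section{Definitions and examples}\label{sect:defns}

Let $M$ be a closed connected smooth manifold with a Riemannian distance $d$, and let $f$ be a diffeomorphism of $M$.

\begin{defn}
A sequence $x_0,\dots,x_n$, $n\ge1$, is an \emph{$\ep$-chain} if $d(f(x_{i-1}),x_i)\le\ep$ for each $i$. The \emph{chain recurrent set} $\crec(f)$ consists of the points that begin and end some $\ep$-chain for every $\ep>0$. The \emph{generalized recurrent set} $\gr(f)$ consists of the points $x$ such that $(x,x)$ belongs to the smallest closed transitive relation containing the graph of $f$. An open set $U$ is \emph{wandering} if $f^n(U)\cap U=\emptyset$ for all $n\ge1$.
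\end{defn}

We have $\gr(f)\subset\crec(f)=\crec(f^{-1})$. Equivalent definitions of $\gr(f)$ are collected in \cite[Section~4]{W}.

\begin{ex}\label{ex:homoclinic}
A point $x$ is \emph{homoclinic} to a fixed point $p\ne x$ if $f^n(x)\to p$ as $n\to\pm\infty$. (We do not assume that $p$ is hyperbolic.) Any closed transitive relation containing the graph of $f$ then contains $(x,p)$ and $(p,x)$, so $x\in\gr(f)$.
\end{ex}

\begin{defn}
A point $x$ is \emph{$C^r$-closable} if every $C^r$ neighborhood of $f$ contains a diffeomorphism for which $x$ is periodic. The definition for vector fields is the same.
\end{defn}

\begin{ex}
Take a smooth flow on the circle that fixes a closed arc pointwise and moves the remaining points clockwise. Every point is chain recurrent, but only the fixed points are generalized recurrent (compare \cite[Section~2]{W}). Adding a small clockwise rotation to the vector field makes the circle a periodic orbit, so every point is $C^\infty$-closable.
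\end{ex}

A \emph{trapping region} for $f$ is a compact set $T$ with $f(T)\subset\Int T$.

\begin{lemma}\label{lem:trapcr}
Let $T$ be a trapping region for $f$. If $x\notin T$ and $f^m(x)\in T$ for some $m>0$, then $x\notin\crec(f)$.
\end{lemma}

\begin{proof}
The point $x$ is not periodic, since otherwise it would lie in $T$. So for small $\ep$, an $\ep$-chain starting at $x$ does not return to $x$ in its first $m+1$ steps. At step $m+1$ it is in $T$, and it cannot leave $T$ afterward.
\end{proof}

\section{A cubic vector field}\label{sect:cubic}

Identify $\R^6$ with $\C^3$, and let the circle act by
\[
R_t(z_1,z_2,z_3)=(e^{it}z_1,e^{3it}z_2,e^{5it}z_3).
\]
Define the vector field $Q=(Q_1,Q_2,Q_3)$ by
\begin{align*}
Q_1&=(98|z_1|^2-14|z_3|^2)z_1-84\bar z_1^2z_2-7\bar z_1\bar z_2z_3+7z_2^2\bar z_3,\\
Q_2&=300\big[(-49|z_1|^2+36|z_2|^2+15|z_3|^2)z_2-5\bar z_1^2z_3+3z_1\bar z_2z_3\big],\\
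Q_3&=500\,(94|z_1|^2-69|z_2|^2-25|z_3|^2)z_3.
\end{align*}
It commutes with every $R_t$. The coefficients matter only through Lemma~\ref{lem:cubic} below.

When $z_1\ne0$, write $z=\rho R_t(1,y,u)$ with $\rho=|z_1|$. We call $s=(y,u)\in\C^2$ the \emph{shape} of $z$. The points of a given shape form a two-dimensional cone. We will use the cones over the two shapes
\[
a=(1,1),\qquad b=(7/6,0).
\]
Near these cones we measure size by
\[
v=\frac{300\log|z_1|+\log|z_2|}{301}=\log\rho+\frac{\log|y|}{301}.
\]
Put $q_j(s)=Q_j(1,y,u)$. Along the flow of $Q$ we have $\dot s=\rho^2S(s)$ and $\dot v=\rho^2\psi(s)$, where
\begin{align*}
S&=\big(q_2-y(\re q_1+3i\im q_1),\ q_3-u(\re q_1+5i\im q_1)\big),\\
\psi&=\tfrac1{301}\big(300\re q_1+\re(q_2/y)\big).
\end{align*}

\begin{lemma}\label{lem:cubic}
The field $Q$ vanishes on the cones over $a$ and $b$, so $S$ and $\psi$ vanish at $a$ and $b$. Moreover:
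\begin{enumerate}
\item The eigenvalues of $DS(a)$ have negative real parts, and those of $DS(b)$ have positive real parts.
\item The function $\psi$ has a nondegenerate local minimum at $a$.
\item For some $\nu\in\C$, near $b$ we have $\psi=\re(\nu u)+O(|s-b|^2)$, and the second component of $S$ is $\frac{125}3u+O(|s-b|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Substitution gives $Q(1,1,1)=Q(6,7,0)=0$.

Near $a$, write $y=1+y_1+iy_2$ and $u=1+u_1+iu_2$. To first order,
\begin{align*}
q_1&=-(77y_1+28u_1)-i(63y_2+14u_2),\\
q_2&=300\big[(77y_1+28u_1)-i(y_2+2u_2)\big],\\
q_3&=-500(138y_1+50u_1).
\end{align*}
So $DS(a)$ splits into two blocks, acting on $(y_1,u_1)$ and on $(y_2,u_2)$:
\[
\begin{pmatrix}23177&8428\\-68923&-24972\end{pmatrix},\qquad
\begin{pmatrix}-111&-558\\315&70\end{pmatrix}.
\]
Their traces are $-1795$ and $-41$, and their determinants are $2107000$ and $168000$. This proves (1) at $a$.

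Since $500(94-69\cdot\frac{49}{36})=\frac{125}3$ and $q_1(b)=0$, the second component of $S$ near $b$ is $u(\frac{125}{3}+O(|s-b|))$. Thus $DS(b)$ is block triangular. On the plane $u=0$ we have $q_1=98-84y$ and $q_2=300(36|y|^2-49)y$. Writing $y=\frac76+y_1+iy_2$, we find that $DS(b)$ multiplies $y_1$ by $301\cdot98$ and $y_2$ by $294$. This proves (1) at $b$.

Collecting terms in $\psi$ gives
\[
\tfrac{301}{300}\psi=|6y-7|^2+|u|^2+\re\big(u\,h(y)\big),\qquad
h(y)=7\bar y^2-7\bar y-\frac5y+\frac{3\bar y}y.
\]
The statement about $\psi$ in (3) follows, with $\nu=\frac{300}{301}h(\frac76)$. At $y=1+y_1+iy_2$, the function $h$ has constant term $-2$ and linear term $12y_1-8iy_2$, and the real part of its quadratic term is $2y_1^2-8y_2^2$. Hence
\[
\tfrac{301}{300}\psi=(u_1+6y_1)^2+2y_1^2+(u_2+4y_2)^2+12y_2^2+O(|s-a|^3),
\]
which proves (2).
\end{proof}

For $\eta>0$, let
\[
Q_\eta(z)=Q(z)+\eta\,(|z_1|^2-2|z_3|^2)\,z.
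\]
The new term does not affect the equation for the shape, and it adds $\eta\rho^2(1-2|u|^2)$ to $\dot v$. Orbits of $Q_\eta$ in the cone over $a$ tend to $0$ in forward time, and those in the cone over $b$ tend to $0$ in backward time.

\section{Trapping regions}\label{sect:trap}

Let $B_r$ be the closed ball of radius $r$ about $0$ in $\C^3$. We consider diffeomorphisms $g$, defined near $0$, that satisfy on $B_r$
\begin{equation}\label{eq:form}
\begin{aligned}
|g(z)-R_\omega(e^Lz+Q_\eta(z))|&\le\ep|z|^3,\\
|g^{-1}(z)-R_{-\omega}(e^{-L}z-Q_\eta(z))|&\le\ep|z|^3.
\end{aligned}
\end{equation}
Here $\omega\in\R$ and $L=\diag(l_1,l_2,l_3)$, with $l_1\in\R$ and $l_2,l_3\in\C$. In the next proposition there is no relation between the sizes of $L$ and $|z|^2$, so the linear term dominates the cubic term near $0$ whenever $L\neq0$.

\begin{prop}\label{prop:trap}
There are positive constants $\eta$, $\ep$, and $r_0$ with the following property. Let $0<r\le r_0$, and let $z_a,z_b\in B_{r/20}$ be points of the cones over $a$ and $b$. Then there are neighborhoods $U_a$ of $z_a$ and $U_b$ of $z_b$, and a number $\lambda>0$, such that for every $g$ satisfying \eqref{eq:form} with $|L|<\lambda$:
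\begin{enumerate}
\item If $L=0$, then forward orbits from $U_a$ and backward orbits from $U_b$ remain in $B_r$ and converge to $0$.
\item If $L\ne0$, then either $U_a$ lies in a trapping region for $g$, or $U_b$ lies in a trapping region for $g^{-1}$. The region is contained in $B_r$.
\end{enumerate}
\end{prop}

\begin{proof}
We work with $g$ near the cone over $a$, where we put $\sigma=s-a$, and with $g^{-1}$ near the cone over $b$, where we put $\sigma=s-b$. Let
\[
\tau=\rho^2,\qquad \mu=|L|/\tau.
\]
For a function $\Phi$, let $D\Phi$ denote its increment under one step of the map, divided by $\tau$. We will choose constants $A$, $\beta$, $\theta$, $\delta$, $K$, $\eta$, $\ep$, $r_0$, in this order, with $\eta\le1$ and $r_0^2\le\ep$. The letters $c$ and $C$ denote positive constants that may depend on $A$ and $\beta$, once these are chosen, but not on the later constants.

\emph{Increments.}
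Suppose that $z\in B_r$, that $\sigma$ is small, and that $\mu\le1$. The functions $s$ and $v$ are invariant under $R_\omega$, and $R_{-\omega}g(z)-z$ has size $O(\tau\rho)$. So the second-order errors in their increments are $O(\tau^2)=O(\ep\tau)$. The linear field $Lz$ moves the shape with velocity $((l_2-l_1)y,(l_3-l_1)u)$, and it changes $v$ at a constant rate $\ell$. Write
\[
\ell=\frac{300\,l_1+\re l_2}{301},\qquad F=(l_2-l_1,\,l_3-l_1).
\]
Since $l_1$ is real, $|\ell|+|F|\ge c|L|$. Near $a$ we obtain
\begin{equation}\label{eq:inca}
\begin{aligned}
D\sigma&=S+F/\tau+O(\mu|\sigma|+\ep),\\
Dv&=\ell/\tau+\psi+\eta(1-2|u|^2)+O(\ep).
\end{aligned}
\end{equation}
Near $b$ we have $D\sigma=-S+O(\mu+\ep)$. There we replace $v$ by $w=v-\frac3{125}\re(\nu u)$. By Lemma~\ref{lem:cubic}(3), the correction cancels the linear term of $\psi$, and the contribution of $L$ to the correction is $O(\mu|\sigma|)$. Therefore
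\begin{equation}\label{eq:incb}
Dw=-\ell/\tau-\eta(1-2|u|^2)+O(|\sigma|^2+\mu^2+\ep).
\end{equation}
The same number $\ell$ appears in \eqref{eq:inca} and \eqref{eq:incb}.

By Lemma~\ref{lem:cubic}(1), at each of $a$ and $b$ there is a positive definite quadratic form $N(\sigma)$ such that, for small $\sigma$,
\begin{equation}\label{eq:N}
DN\le-c|\sigma|^2+C(\mu^2+\ep).
\end{equation}

\emph{Four barrier functions.}
Define
\[
H_a^+=v+AN,\qquad H_b^+=w+AN,\qquad H_b^-=w-AN.
\]
Choose $A$ so large that the negative term in \eqref{eq:N} absorbs the terms of order $|\sigma|^2$ in \eqref{eq:inca} and \eqref{eq:incb}. For small $\sigma$, the quantity $1-2|u|^2$ is at most $-\frac12$ near $a$ and at least $\frac12$ near $b$. So
\begin{gather}
DH_a^+\le-\eta/2+C(\mu+\ep),\qquad DH_b^+\le-\eta/2+C(\mu+\ep),\label{eq:top}\\
DH_b^-\ge-\ell/\tau-C(\mu^2+\eta+\ep).\label{eq:botb}
\end{gather}

The fourth function depends on a level $\tau_0\ge2|L|$, which is fixed below. Put $P=F/\tau_0$, so that $|P|\le C$, and define
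\[
H_a^-=v+\beta\langle P,\sigma\rangle,
\]
using the standard real inner product on $\C^2$. Suppose that $\tau_0/2\le\tau\le2\tau_0$. Then $\langle P,F/\tau\rangle\ge|P|^2/2$, and Lemma~\ref{lem:cubic}(2) and \eqref{eq:inca} give
\[
DH_a^-\ge\ell/\tau+c|\sigma|^2+\tfrac12\beta|P|^2-C\beta|P||\sigma|-C(\eta+\ep).
\]
Choose $\beta$ small enough that the cross term is absorbed. For some $c_0>0$ we then have
\begin{equation}\label{eq:bota}
DH_a^-\ge\ell/\tau+c_0|P|^2-C(\eta+\ep)\qquad\text{when }\tau_0/2\le\tau\le2\tau_0.
\end{equation}

\emph{The regions.}
Choose $\theta>0$ so small that on $\{N\le\theta\}$ all of these estimates hold, $|z|\le2\rho$, and each of the four functions differs from $\log\rho$ by less than $1/100$. By \eqref{eq:N}, we can choose $\delta\in(0,\frac12)$ such that, for small $\ep$,
\begin{equation}\label{eq:side}
DN<0\qquad\text{when }\mu\le2\delta\text{ and }\theta/2\le N\le\theta.
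\end{equation}
Assume for now that $L\ne0$, and let $\tau_0=|L|/\delta$. For $K\ge1$, define the compact sets
\begin{align*}
T_a&=\{N\le\theta,\ \ H_a^-\ge\tfrac12\log\tau_0,\ \ H_a^+\le\log(r/10)\},\\
T_b&=\{N\le\theta,\ \ H_b^-\ge\tfrac12\log(K\tau_0),\ \ H_b^+\le\log(r/10)\},
\end{align*}
near the cones over $a$ and $b$ respectively. Both lie in $B_r$, and $\mu\le2\delta$ on both. If $U_a$ and $U_b$ are small neighborhoods of $z_a$ and $z_b$, and $\lambda$ is small, then $U_a\subset T_a$ and $U_b\subset T_b$.

On these sets all increments are $O(\tau)=O(\ep)$. For small $\ep$, one step therefore changes $N$ by less than $\theta/2$ and each barrier function by less than $1/10$. To show that one of the sets is a trapping region, it is enough to show that each of its three defining functions moves strictly inward whenever it is within this distance of its bound.

For $N$ this is \eqref{eq:side}. Near the upper bound for $H^+$ we have $\tau\ge r^2/200$, so $\mu\le\ep$ if $\lambda\le\ep r^2/200$. Then \eqref{eq:top} gives $DH^+\le-\eta/4$, provided that $\ep$ is small compared with $\eta$. It remains to check the lower bound for at least one of the two sets.

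\emph{The alternative.}
Let $m=\ell/\tau_0$. There is a constant $c_1>0$ such that $|m|+|P|\ge2c_1\delta$. Put
\[
\kappa=\min\{c_1\delta/2,\ c_0c_1^2\delta^2/4\}.
\]

Suppose first that $m\ge-\kappa$. Near the lower bound of $T_a$ we have $\tau_0/2\le\tau\le2\tau_0$. If $|P|\ge c_1\delta$, then $\ell/\tau+c_0|P|^2\ge-2\kappa+4\kappa$. Otherwise $|m|\ge c_1\delta\ge2\kappa$, which forces $m\ge2\kappa$ and so $\ell/\tau\ge\kappa$. In either case, \eqref{eq:bota} gives
\[
DH_a^-\ge\kappa-C(\eta+\ep).
\]

Suppose instead that $m<-\kappa$. Near the lower bound of $T_b$ we have $K\tau_0/2\le\tau\le2K\tau_0$. Hence $-\ell/\tau\ge\kappa/(2K)$ and $\mu\le2\delta/K$, and \eqref{eq:botb} gives
\[
DH_b^-\ge\frac{\kappa}{2K}-\frac{C\delta^2}{K^2}-C(\eta+\ep).
\]

Choose $K$ so large that $C\delta^2/K^2\le\kappa/(4K)$. Then choose $\eta$ small compared with $\kappa/K$, and $\ep$ small compared with $\eta$. With these choices, $T_a$ is a trapping region for $g$ in the first case, and $T_b$ is a trapping region for $g^{-1}$ in the second. This proves (2).

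If $L=0$, omit the lower bounds from the definitions of $T_a$ and $T_b$. Now $\mu=0$, so \eqref{eq:side} and \eqref{eq:top} show that both sets are invariant under their respective maps, and that $H^+$ decreases by at least $\eta\tau/4$ at every step. If $H^+$ stayed bounded below along an orbit, so would $\log\tau$, which is impossible. Thus $H^+\to-\infty$, and the orbit converges to $0$. This proves (1).
\end{proof}

\section{Failure of the closing lemma}\label{sect:closing}

Fix $\eta$, $\ep$, and $r_0$ as in Proposition~\ref{prop:trap}, and define the polynomial vector field
\[
X_0(z)=(iz_1,3iz_2,5iz_3)+Q_\eta(z).
\]
Its two summands commute. Its time-one map $f_0$ therefore satisfies
\[
f_0^{\pm1}(z)=R_{\pm1}\big(z\pm Q_\eta(z)+O(|z|^5)\big).
\]
A standard normal form argument shows that \eqref{eq:form} accounts for all $C^3$-small perturbations.

\begin{lemma}\label{lem:normal}
There is an $r\in(0,r_0]$ such that every $g$ that is sufficiently $C^3$-close to $f_0$ on a fixed neighborhood of $0$ satisfies \eqref{eq:form} on $B_r$, after a polynomial change of coordinates. As $g\to f_0$, the change of coordinates tends to the identity, $\omega\to1$, and $L\to0$.
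\end{lemma}

\begin{proof}
The eigenvalues $e^{\pm i},e^{\pm3i},e^{\pm5i}$ of $Df_0(0)$ are distinct and different from $1$. So $g$ has a unique fixed point near $0$. An affine change of coordinates close to the identity moves it to $0$ and makes the linear part complex diagonal. We can write this linear part as $R_\omega e^L$ with $l_1$ real.

A quadratic resonance among the eigenvalues would mean that $e^{ij}=1$ for an integer $j$ that is a sum of three odd numbers. There is no such $j$. Hence the homological operator on quadratic maps is invertible, uniformly for $g$ near $f_0$, and a quadratic change of coordinates removes the quadratic terms of $g$. Since $f_0$ has no quadratic terms, this change tends to the identity as $g\to f_0$.

Call the resulting map $G$. Then $G^{\pm1}\to f_0^{\pm1}$ in the $C^3$ topology on a fixed ball, and none of these maps has quadratic terms. By Taylor's theorem,
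\[
G^{\pm1}(z)-DG^{\pm1}(0)z=f_0^{\pm1}(z)-R_{\pm1}z+o(1)\,|z|^3,
\]
where $o(1)\to0$ uniformly in $z$ as $g\to f_0$. Choose $r$ so that the $O(|z|^5)$ terms in $f_0^{\pm1}$ are at most $\ep|z|^3/2$ on $B_r$. Then \eqref{eq:form} holds for $g$ close enough to $f_0$.
\end{proof}

\begin{thm}\label{thm:main}
Let $M$ have dimension six. There is a $C^\infty$ vector field $X$ on $M$ whose time-one map $f$ has a fixed point $p$ and a point $x$ homoclinic to $p$, with the following property. There are neighborhoods $U$ of $x$ in $M$ and $\nbhd$ of $f$ in $\Diff^3(M)$ such that, for every $g\in\nbhd$, with $p_g$ the continuation of $p$:
\begin{enumerate}
\item The set $U$ is wandering for $g$.
\item If the eigenvalues of $Dg(p_g)$ are $e^{\pm i\omega},e^{\pm3i\omega},e^{\pm5i\omega}$ for some $\omega$ near $1$, then every point of $U$ is homoclinic to $p_g$. In particular, $U\subset\gr(g)$.
\item Otherwise, $U\cap\crec(g)=\emptyset$.
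\end{enumerate}
Thus $x\in\gr(f)$, and $x$ is not $C^r$-closable for any $r$ with $3\le r\le\infty$.
\end{thm}

\begin{proof}
Identify a closed ball in $M$ with $B_1$, let $p$ be its center, and let $X=X_0$ near this ball. Orbits in the cone over $b$ leave $B_1$ transversely, and orbits in the cone over $a$ enter it transversely. Choose one orbit of each kind and join them by a smooth embedded arc outside $B_1$. Extend $X$ to $M$ so that this arc is an orbit segment. Any point $x$ of the arc outside $B_1$ is homoclinic to $p$.

Take $r$ from Lemma~\ref{lem:normal}. Choose $n$ so large that $z_a=f^n(x)$ and $z_b=f^{-n}(x)$ lie in $B_{r/20}$, on the cones over $a$ and $b$. Let $U_a$, $U_b$, and $\lambda$ be given by Proposition~\ref{prop:trap}. Since $x$ is not periodic, we can choose $U$ disjoint from $B_1$, and then $\nbhd$, so small that for every $g\in\nbhd$:
\begin{itemize}
\item $g^j(U)\cap U=\emptyset$ for $1\le j\le n$;
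\item in the coordinates of Lemma~\ref{lem:normal}, $g$ satisfies \eqref{eq:form} with $|L|<\lambda$, and the ball $B_r$ is disjoint from $U$;
\item in these coordinates, $g^n(U)\subset U_a$ and $g^{-n}(U)\subset U_b$.
\end{itemize}
By Proposition~\ref{prop:trap}, either $g^j(U)\subset B_r$ for all $j\ge n$, or $g^{-j}(U)\subset B_r$ for all $j\ge n$. Either alternative implies (1).

The hypothesis of (2) says that $L=0$. So (2) follows from Proposition~\ref{prop:trap}(1) and Example~\ref{ex:homoclinic}. If $L\ne0$, then (3) follows from Proposition~\ref{prop:trap}(2) and Lemma~\ref{lem:trapcr}, applied to $g$ or to $g^{-1}$.
\end{proof}

\begin{remark}
The maps in case (2) form a submanifold of $\nbhd$ of codimension five, and each of them is again a counterexample. A five-parameter family that crosses this submanifold transversely cannot be perturbed off it.
\end{remark}

The theorem also settles the connecting problem for $r\ge3$. For $r=1$, Hayashi's connecting lemma (\cite{Ha}), in the form given by Wen and Xia (\cite{WX}), solves that problem when the two limit sets share a nonperiodic point. In our example they share only a fixed point.

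\begin{cor}
There are points $q$ and $q'$ in $M$ with $\omega_f(q)=\alpha_f(q')=\{p\}$ such that $q'$ is not in the forward orbit of $q$ for any $g$ sufficiently $C^3$-close to $f$.
\end{cor}

\begin{proof}
Let $q=f(x)$ and $q'=f^{-1}(x)$. For $g$ close to $f$, both $g^{-1}(q)$ and $g(q')$ lie in $U$. An orbit from $q$ to $q'$ would contradict Theorem~\ref{thm:main}(1).
\end{proof}

\section{Other dimensions and other smoothness classes}\label{sect:other}

\begin{thm}\label{thm:all}
Every closed manifold of dimension at least six carries a $C^\infty$ vector field with a homoclinic point $x$ that is not $C^r$-closable for any $r\ge3$, either for the vector field or for its time-one map.
\end{thm}

\begin{proof}
It is enough to find a neighborhood of $x$ that is wandering for every diffeomorphism $C^3$-close to the time-one map. Indeed, $C^3$-close vector fields have $C^3$-close time-one maps, and a point on a periodic orbit of a flow is recurrent for the time-one map. In dimension six we apply Theorem~\ref{thm:main}.

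A manifold of dimension $6+k$, $k\geq1$, contains a copy of $S^6\times D^k$. Let $X$, $x$, $U$, and $\nbhd$ be given by Theorem~\ref{thm:main} on $S^6$. Use the vector field $(X(\xi),-\Lambda\zeta)$ at $(\xi,\zeta)\in S^6\times D^k$, and extend it arbitrarily. The point $(x,0)$ is homoclinic. For large $\Lambda$, the sphere $S^6\times\{0\}$ is $3$-normally attracting.

We use the persistence theorem for normally hyperbolic manifolds (\cite[Theorem~4.1]{HPS}). It implies that every $g$ that is $C^3$-close to the time-one map has an invariant sphere that is $C^3$-close to $S^6\times\{0\}$. It also implies that projection along the strong stable leaves is a continuous map from $S^6\times D^k$ to this sphere that commutes with $g$ and is close to the product projection. The restriction of $g$ to the sphere, read in the coordinate $\xi$, belongs to $\nbhd$. The set $S^6\times D^k$ is forward invariant under $g$. So $U'\times\Int D^k$ is wandering for $g$, where $U'$ is a fixed neighborhood of $x$ with closure in $U$.
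\end{proof}

\begin{cor}
On a closed real-analytic manifold of dimension six, the vector field in Theorem~\ref{thm:all} can be taken to be real-analytic.
\end{cor}

\begin{proof}
Analytic vector fields are $C^3$-dense. In particular, some finite-dimensional space of analytic fields maps onto the space of $1$-jets at $p$. Approximate $X$ by an analytic field, and add a small element of this space to obtain an analytic field with the same $1$-jet as $X$ at $p$. Its time-one map lies in $\nbhd$ and falls under case (2) of Theorem~\ref{thm:main}.
\end{proof}

Finally, three derivatives are exactly what the example needs.

\begin{prop}
The point $x$ of Theorem~\ref{thm:main} is $C^{2+\alpha}$-closable, for $X$ and for $f$, for every $\alpha<1$.
\end{prop}

\begin{proof}
The circle acts freely on $\{z_1\ne0\}$, with $\{z_1>0\}$ as a cross-section. Inside $B_1$, join the ray through $(1,1,1)$ to the ray through $(6,7,0)$ by an embedded arc in this cross-section. We can then find a smooth field $Q'$ that commutes with every $R_t$, equals $Q_\eta$ outside $B_1$, and has an orbit that comes in along the first ray and goes out along the second.

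For small $r$, replace $Q_\eta(z)$ by $r^3Q'(z/r)$ in the definition of $X$. This changes $X$ only on $B_r$, and by $O(r^{1-\alpha})$ in the $C^{2+\alpha}$ norm. The forward orbit of $x$ now crosses $B_1$ in a finite time $t(r)$ and leaves along the cone over $b$. Up to a fixed rotation, its exit point is the image under $R_{t(r)}$ of a fixed point of that cone. The function $t(r)$ is continuous and tends to infinity as $r\to0$. So for a sequence of values $r\to0$, the exit point is that of the original homoclinic orbit, and $x$ is periodic for the flow. Multiplying the field by a constant close to $1$ makes the period rational, and then $x$ is periodic for the time-one map.
\end{proof}

We do not know whether a different example can resist all $C^2$-small perturbations, or whether there is an example of this kind on a surface.

\end{document}
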